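# Zero-surgery characterizes the torus knots T(2,2g+1)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that 0 is a characterizing slope for every torus knot T(2,2g+1). To our knowledge, these are the first knots of genus greater than one shown to be determined by their 0-surgeries. The case g = 2 settles the conjecture that the cinquefoil has no friend.

## 1. Introduction

Following Abe–Kegel–Weiss [AKW], two distinct knots in S³ are *friends* if their 0-surgeries are orientation-preservingly diffeomorphic. Friends are plentiful, but few knots are known to have none:

- the unknot, the trefoils and the figure-eight knot (Gabai [Ga], 1987);
- the nearly fibered genus-one knots, including 5₂ (Baldwin–Sivek [BS1, BS2]);
- most twisted Whitehead doubles, including all twist knots (Merz–Santoro [MS], 2026).

All of these have genus at most one. In higher genus, Baldwin–Sivek [BS3] proved that an L-space knot is determined by its 4-dimensional 0-trace, and that two L-space knots cannot be friends. They asked whether 0-surgery characterizes every L-space knot, and noted that this was open even for T(2,5). The paper [AKW] records the conjecture that T(2,5) has no friend, and checks it against all prime knots with at most 20 crossings.

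**Theorem.** *Let g ≥ 2 and let K ⊂ S³ be any knot. If S³₀(K) is orientation-preservingly diffeomorphic to S³₀(T(2,2g+1)), then K = T(2,2g+1).*

The same follows for the mirror images. So there are knots of every genus without friends, and the question of Baldwin–Sivek has a positive answer for all alternating L-space knots. We do not settle it for other L-space knots.

Since 6₃ has a friend [AT], we also obtain the following.

**Corollary.** *The minimal crossing number of a knot that has a friend is six.*

**Outline.** Let K be a friend of T = T(2,2g+1). Floer homology forces the monodromy of K to have exactly one interior fixed point (§§2–3). This lets us view the dual knot of K as a geodesic in the fiber of T. A degree argument shows that the geodesic is embedded over each period (§4). This determines the signs of two integers attached to the pair (§5). These signs contradict a grading computation if g ≥ 3 (§6), and the Casson–Walker surgery formula if g = 2 (§7).

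The use of Floer homology to count fixed points, and of connected sums to raise the genus, comes from [BHS, Ni, GS]. The idea of recovering T from the fixed point of its closed monodromy comes from [BS3].

**Conventions.** Floer homology has coefficients in 𝔽 = ℤ/2. Put q = 2g+1, let T be the positive torus knot T(2,q), and let M = S³₀(T). Throughout, we assume for a contradiction that K is a friend of T. By [Ga], K is fibered of genus g. It has the same Alexander polynomial as T.

## 2. Floer homology of a friend

For s ≥ 0, let

$$R_s=H_*\big(CFK^\infty(K)\{i<0,\ j\ge s\}\big).$$

This is a finite-dimensional graded 𝔽[U]-module. It is the kernel of the surjection $v_s:H_*(A_s^+)\to HF^+(S^3)$.

By the surgery formula [OS3], $HF^+(S^3_0(K),\mathfrak s_s)$ is the homology of the cone of $v_s+h_s$, and likewise for the hat version. Here $v_s$ has degree 0 and $h_s$ has degree −2s. Filtering by degree shows that, for any knot and s > 0,

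$$HF^+(S^3_0(K),\mathfrak s_s)\cong R_s\quad\text{as relatively }\mathbb Z/2s\text{-graded vector spaces.}\tag{1}$$

**Proposition 1.** *The module $R_{g-2}$ is one-dimensional, supported in degree δ−2 for some δ with 0 ≤ δ ≤ g−2. Moreover, $\dim\widehat{HFK}(K,g-1)\le3$.*

*Proof.* Let 0 ≤ s < g. Computing with T gives $\dim\widehat{HF}(M,\mathfrak s_s)=2$.

For K, if $\hat v_s$ vanishes on homology, then so does $\hat v_{-s}$, and hence so does $\hat h_s$. The target is one-dimensional, so

$$\dim H_*(\operatorname{Cone}\hat v_s)\le\dim H_*(\operatorname{Cone}(\hat v_s+\hat h_s))=2.$$

The left side is twice the number of cyclic summands of $R_s$. Thus $R_s$ is cyclic. Its dimension is determined by its Euler characteristic, and so by the Alexander polynomial. It equals

$$\ell_s=\lceil (g-s)/2\rceil .$$

Let $r_s$ be the homogeneous generator of $R_s$. The formula $d_{1/2}(S^3_0(K))=\frac12-2V_0(K)$ [OS1, NW] gives $V_0(K)=V_0(T)=\ell_0$. So $R_0$ consists of the tower elements in degrees −2ℓ₀, …, −2, and $\deg r_0=-2$.

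The quotient map $R_s\to R_{s+1}$ has degree 0. Multiplication by U induces a map $R_{s+1}\to R_s$ of degree −2. Their composite is U, which is nonzero when s ≤ g−3. For such s the two maps are therefore

$$r_s\mapsto U^a r_{s+1},\qquad r_{s+1}\mapsto U^b r_s,\qquad a+b=1.$$

Hence $\deg r_{s+1}-\deg r_s=2a\in\{0,2\}$. If g−s is odd, then $\ell_{s+1}<\ell_s$, so the second map is not onto and a = 0. Summing over 0 ≤ s ≤ g−3 gives 0 ≤ δ ≤ 2(⌊g/2⌋−1) ≤ g−2.

Finally, a reduced complex for $R_{g-2}$ has the form $\mathbb F\to\widehat{HFK}(K,g-1)\to\mathbb F$. Its homology has dimension one, which gives the last claim. ∎

## 3. Two closed orbits

### The fibration of T

Take two regular ideal hyperbolic q-gons P₀ and P₁. Parametrize each boundary counterclockwise by ℝ/qℤ, compatibly with the dihedral symmetry, so that *side x* is (x−½, x+½) for x ∈ ℤ/q. Glue the point x+ε of ∂P₀ to the point x−ε of ∂P₁. The result is a complete hyperbolic surface S of genus g with one cusp.

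Let ψ be the isometry that exchanges the polygons and acts on their boundaries by a ↦ a−1. It has order 2q and no fixed point. The quotient is a once-punctured sphere with cone points of orders 2 and q.

The curve crossing sides x, x+1, x+2, … goes around the cusp in 2q steps, keeping the cusp on its right. This is the boundary orientation, and ψ⁻¹ advances the curve by one step. So ψ⁻¹ is the standard periodic monodromy of T, and

$$N:=S^3\setminus T=(S\times\mathbb R)\big/\big((p,u)\sim(\psi p,u+1)\big).$$

A section of N → S¹ is the graph of a path γ: ℝ → S with γ(u+1) = ψγ(u). The meridian of T is the section that moves one step backward around the cusp.

Filling the cusp gives M = N ∪ c, with closed fiber Σ, where c is the dual knot of T. The closed monodromy has exactly one fixed point. It has index 1, and its orbit is c.

### The fibration of K

Since b₁(M) = 1, the fibration of M is unique up to isotopy. So the dual knot μ of K is also a section of M → S¹.

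The meridians of T and K define *surgery framings* of c and μ. We regard a framing of a section as a vector field tangent to the fibers. A counterclockwise turn adds +1.

Recall that freely homotopic sections are isotopic through sections.

**Proposition 2.** *The monodromy of K is pseudo-Anosov. After a fiberwise isotopy, its suspension flow Φ on M has the following properties.*

1. *Its only closed orbits of period one are μ and c.*
2. *The orbit μ has one prong, and has rotation number 0 in the surgery framing.*
3. *The rotation number θ of Φ about c, in the surgery framing, is not an integer.*
4. *The knot μ ⊂ N is the graph of a nonconstant geodesic γ: ℝ → S of constant speed.*

*Proof.* Regard the monodromy h of K as a map of Σ fixing a marked point.

A reducing system for h would give one for the closed monodromy. There is none, since its quotient orbifold is S²(2,q,2q). If h were periodic, K would be a torus knot. The Alexander polynomial and V₀ would then force K = T. So h is pseudo-Anosov.

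The marked point has only one prong, since otherwise h would be pseudo-Anosov on the closed surface. Its rotation number is therefore an integer. A fibered knot in S³ has fractional Dehn twist coefficient of absolute value less than 1 [KR, Theorem 4.5]. This proves (2).

Ni [Ni] proved that the monodromy of a fibered knot is freely isotopic to a map with at most $\dim\widehat{HFK}(K,g-1)-1$ fixed points. The interior fixed points of a pseudo-Anosov map lie in distinct essential Nielsen classes [JG]. By Proposition 1, h has at most two unmarked fixed points.

Each of these has index 1 if its prongs are rotated, and negative index otherwise. The marked point has index 0, and the Lefschetz number on Σ is 1. So there is exactly one unmarked fixed point, and its prongs are rotated.

The Nielsen class of this point on Σ is essential. Its orbit is thus freely homotopic to c, and we isotope it to c. This gives (1) and (3).

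The class of μ in π₁(N) now determines a lift Ψ of ψ to ℍ². It is not elliptic, because ψ has no fixed point. If it were parabolic, μ would be homotopic to c in M, and h would be periodic. So Ψ is hyperbolic, and we isotope μ in N to the section given by its axis. ∎

## 4. The geodesic is embedded over each period

**Proposition 3.** *The map γ is injective on every closed interval of length one.*

*Proof.* Suppose γ(u) = γ(u′) with 0 < u′−u ≤ 1. Since ψ has no fixed point, u′−u < 1.

We may assume that the intersection is transverse. Otherwise γ is closed, with period less than one. It then either has a transverse self-intersection of the required kind, or is simple and ψ-invariant. The latter would give an essential torus in the exterior of T.

Let $\tilde\gamma$ be the lift of γ with $\tilde\gamma(s+1)=\Psi\tilde\gamma(s)$. There is a lift D of ψ such that

$$\tilde\gamma(u)=D\tilde\gamma(u'-1),$$

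and the geodesics $\tilde\gamma$ and $D\tilde\gamma$ cross transversely at this point. Since 0 < u−(u′−1) < 1, the translation length of D is smaller than that of Ψ. So D is not conjugate to Ψ.

Blow up the orbit c to a torus, and extend Φ over the cusp as a product. This creates no new orbit of period one, because θ ∉ ℤ. Let $F_{s,r}:\mathbb H^2\to\mathbb H^2$ be the lifted flow from height s to height s+r. For r ∈ [0,1], it moves points a distance at most some constant κ.

Let $F^\lambda_{s,r}$, for λ ∈ [0,1], be the geodesic homotopy from the identity to $F_{s,r}$. Identify ℍ² with the unit disc in ℂ. For large L, define

$$W(s,r,\lambda)=F^\lambda_{s,r}(\tilde\gamma(s))-D\tilde\gamma(s+r-1)$$

on the box [−L,L] × [0,1] × [0,1]. Consider its faces.

- On the faces r = 0 and λ = 1, W has the form Ψp − Dp. This is nonzero, since distinct lifts of ψ agree nowhere.
- On the faces s = ±L, W is nonzero, since $\tilde\gamma$ and $D\tilde\gamma$ diverge.
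- On the face λ = 0, W has exactly one zero. It is interior and nondegenerate.

Hence W has winding number ±1 around the boundary of the remaining face, r = 1.

On that face, $W=B(\tilde\gamma(s),s,\lambda)$, where

$$B(p,s,\lambda)=F^\lambda_{s,1}(p)-Dp.$$

The function B never vanishes for λ = 0, since D has no fixed point. It never vanishes for λ = 1, since a zero would give a period-one orbit in the class D, whereas the only such orbit in N is μ. So the winding number is unchanged if we homotope $\tilde\gamma|_{[-L,L]}$ relative to its endpoints.

Every zero of B has p in the set Z = {p : dist(p,Dp) ≤ κ}. If Z is nonempty, it is a horoball or a bounded neighborhood of the axis of D.

The geodesic $\tilde\gamma$ crosses its D-translate transversely. So neither of its endpoints is fixed by D. If D is hyperbolic, $\tilde\gamma$ does not cross the axis, since a geodesic crossing the axis is disjoint from its translate.

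Thus for large L the points $\tilde\gamma(\pm L)$ lie in the same component of ℍ² ∖ Z. Homotope the path off Z. Then B has no zero on the face, so the winding number is 0. This is a contradiction. ∎

## 5. Two inequalities

Let c′ and μ′ be the push-offs of c and μ along their surgery framings. For a 2-chain A in M with ∂A = c−μ, define:

- e(A), the Euler number on A of the tangent bundle to the fibers, relative to these framings;
- Q(A) = A·c′ + A·μ′, the relative self-intersection number.

Adding Σ to A changes (e,Q) by (2−2g, 2).

Let n be the surgery framing of μ, viewed as a knot in S³ = N ∪ T. Since lk(μ,T) = 1, a Seifert surface for μ with reversed orientation gives a chain A₀ with

$$A_0\cdot c'=0,\qquad A_0\cdot\mu'=-n.$$

Put e = e(A₀). The aim of this section is to prove the following.

**Proposition 4.** *We have e ≥ 1, n ≤ 0 and −1 < θ < 0.*

### 5.1 Chords

The sides of the polygons cut γ into chords $C_t\subset P_{t\bmod2}$, for t ∈ ℤ. We have $\psi C_t=C_{t+k}$ for some odd k > 0. The chord $C_t$ runs from

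$$x_t+\varepsilon_t\quad\text{to}\quad x_{t+1}-\varepsilon_{t+1}.$$

Here |εₜ| < ½, and the integers xₜ are chosen so that $j_t=x_{t+1}-x_t\in[1,q-1]$. We call the start of Cₜ *passage t*. For some integer w,

$$x_{t+k}=x_t+wq-1,\qquad\varepsilon_{t+k}=\varepsilon_t.$$

Since γ does not simply circle the cusp, k ≥ 3 and not all jₜ equal 1. By Proposition 3:

**(∗)** If $C_s$ and $C_t$ lie in the same polygon and 0 < |s−t| < k, then they are disjoint.

**Lemma 5.** *For all t, $j_t+j_{t+1}\le q-1$ and $\varepsilon_t>0$.*

*Proof.* Suppose first that some $j_t=q-1$. Among the endpoints of all such chords, choose one with smallest ε. Say it is the start of Cₜ, so that $\varepsilon_t\le\varepsilon_{t+1}$.

The chord Cₜ cuts off the corner arc $[x_t-1-\varepsilon_{t+1},\,x_t+\varepsilon_t]$. The chord $\psi C_{t-1}$ ends at $x_t-1-\varepsilon_t$, which lies in this arc. By (∗), it also starts inside the arc. So $j_{t-1}=q-1$ and $\varepsilon_{t-1}<\varepsilon_t$, contradicting minimality. If the chosen endpoint is the end of Cₜ, use $\psi^{-1}C_{t+1}$ in the same way. Thus all jₜ ≤ q−2.

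Relabel the sides so that $x_{t+1}=0$. Then $C_{t+1}$ joins sides 0 and $j_{t+1}$, while $\psi C_t$ joins sides $q-1-j_t$ and q−1. If $j_t+j_{t+1}\ge q$, these chords cross, contrary to (∗).

Finally, lift to ℍ². The forward endpoint of the geodesic lies beyond side $x_t+j_t$ of the polygon containing Cₜ. Consider the geodesic with the same backward endpoint that passes through the midpoint of side xₜ. By the half-turn symmetry about that midpoint, it ends beyond side $x_t+q-j_{t-1}$. Since $j_t<q-j_{t-1}$, our geodesic passes to the right of it. That is, εₜ > 0. ∎

Summing the first inequality over a period gives 2(wq−1) ≤ k(q−1). Since k ≥ 3, this gives w < k/2. Therefore

$$\rho:=\frac{k+1}{2}-w\ge1.\tag{2}$$

### 5.2 A nonseparating curve

Reindex so that ε₀ is maximal and γ(0) is passage 0. Let $C_*$ be the chord of P₁ from $x_0-1+\varepsilon_0$ to $x_0-\varepsilon_0$. It joins γ(1) to γ(0).

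By maximality, γ does not enter the open corner cut off by $C_*$, or any ψ-translate of that corner. By Proposition 3,

$$\eta=\gamma[0,1]\cup C_*$$

is a simple closed curve.

**Lemma 6.** *The curve η is nonseparating.*

*Proof.* Suppose η separates. Along each side, its crossings then alternate in direction and are even in number. Since all εₜ > 0, the crossings on one half of a side all have the same direction. So passages 0, …, k have this property:

**(†)** Each side is crossed once in each direction, or not at all.

Let t ≥ 0 be least with jₜ ≥ 2. For 0 ≤ s < t, passages s and k+s+1 have the same side and direction. So (†) also holds for passages t, …, t+k. From now on we consider only these passages. Put $y=x_t$ and $z=x_{t+1}$, and let P′ be the polygon not containing Cₜ.

Passage t leaves P′ through side y, and passage t+k enters P′ through side y−1. The other passages are the endpoints of the chords

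$$C_{t+1},\,C_{t+3},\,\dots,\,C_{t+k-2}\subset P'.$$

Start at the entry to P′ through side y. Follow its chord to an exit, jump to the entry on the same side, and repeat. By (†), this process is well defined and never repeats a chord. So it ends with an exit through side y−1.

The chord $C_{t+k}\subset P'$ has on its right the arc

$$(y-1+\varepsilon_t,\ z-1-\varepsilon_{t+1}).$$

Our chain starts in this arc and ends outside it. By (∗), none of its chords crosses $C_{t+k}$. So it leaves the arc by a jump on side z−1. Hence there is a passage s, with t+2 ≤ s ≤ t+k−1, that leaves P′ through side z−1 and has $\varepsilon_s>\varepsilon_{t+1}$.

The chord $C_s$ starts at $z-1+\varepsilon_s$. This point lies in both of the arcs

$$(y+\varepsilon_t,\ z-\varepsilon_{t+1})\quad\text{and}\quad(z-1+\varepsilon_{t+1},\ z-1+j_{t+1}-\varepsilon_{t+2}).$$

These are the arcs to the right of $C_t$ and $C_{t+k+1}$. By (∗), $C_s$ also ends in both.

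Lemma 5 gives $z-1+j_{t+1}\le y+q-2$. So the two arcs meet only inside (z−1, z), and $C_s$ ends on side z. Passages t+1 and s+1 then cross side z in the same direction, contradicting (†). ∎

### 5.3 Proof of Proposition 4

Let b ∈ ℤ be the framing of μ ⊂ S³ given by the left normal to γ.

**Step 1: b ≤ 0.** The Seifert form of T is negative definite. By Lemma 6, the framing f of η induced by the fiber satisfies f ≤ −1.

The translates of $C_*$ form a curve around the cusp. Its suspension is a torus bounding a neighborhood of T. By reparametrizing γ, isotope the framed knot μ to

$$(\gamma[0,1]\times\{0\})\ \cup\ (\{\gamma(1)\}\times[0,1]).$$

The vertical segment lies on this torus. It has the same endpoints as $C_*$, and differs from $C_*$ by one meridian of T. Along both arcs the framing is normal to the torus.

So μ is obtained from η by a right-handed full twist of the strand $C_*$ with the parallel strand of T. This adds one to the framing. Hence b = f+1 ≤ 0.

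**Step 2: n ≤ b and −1 < θ < 0.** The rotation number at a puncture is the translation number of the monodromy on the ordered set of arcs leaving that puncture. In particular, if one essential arc is moved clockwise by at most a full turn, the rotation number lies in [−1,0]; see [IK, §4].

Let a be the part of side x₀ that runs from γ(0) to the cusp on its right. By maximality of ε₀ and Proposition 3, the arcs

$$a_u=a\cup\gamma[0,u]\subset S\times\{u\},\qquad 0\le u\le1,$$

are embedded. They transport a once around the fibration of N ∖ μ. The returning arc is $\psi^{-1}a\cup\gamma[-1,0]$. Its interior is disjoint from a, so we can compare the two arcs by the directions of their ends.

At μ, the end turns from pointing right to pointing backward along γ. This is a clockwise turn of less than a full turn, relative to the framing b. By Proposition 2(2), the rotation number in this framing is n−b. So n ≤ b ≤ 0.

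At c, the end is stationary in S, while the meridian of T moves one step counterclockwise about the cusp. Relative to the surgery framing, the end therefore moves clockwise by 1/(2q) of a turn. So θ ∈ [−1,0]. Since θ ∉ ℤ, we get −1 < θ < 0.

**Step 3: e ≥ 1.** Replace P₀ and P₁ by regular Euclidean polygons glued by translations. The derivative of ψ is then a constant rotation. So a constant vector field, rotated uniformly with u, trivializes the fiber tangent bundle over N.

In this trivialization, e is the winding number of the framing along the meridian of T, minus that along μ. The uniform rotation cancels in the difference.

A path entering a polygon through side x and leaving through side x+j, perpendicularly to both, turns through j/q − ½ of a full turn. The meridian of T is one such path, with j = q−1 and the normal framing. Hence

$$e=\Big(\frac12-\frac1q\Big)-\sum_{t=0}^{k-1}\Big(\frac{j_t}{q}-\frac12\Big)-(n-b)=\rho+b-n.$$

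By (2) and Step 2, e ≥ 1. ∎

## 6. Proof of the Theorem for g ≥ 3

Let m be the Maslov grading of $\widehat{HFK}(K,g)\cong\mathbb F$. We compare two computations involving m.

**Lemma 7.** $|m|=(g-1)\big(e-(g-1)n\big)$.

*Proof.* Up to a universal sign, m is the Hopf invariant of the plane field of the open book of K; see [OS2, Proposition 4.6] and [He]. The corresponding number for T is 0.

The 2-handle of the 0-trace $X_K$ carries a standard almost complex structure. It interpolates between this plane field and the tangent planes to the fibers of M [El]. The same holds for $X_T$.

Cap off M by an almost complex 4-manifold V inducing the fiber planes. Then $X_K\cup V$ and $X_T\cup V$ are almost complex away from a point. Up to a common sign and additive constant, the two Hopf invariants are their values of (c₁² − 2χ − 3σ)/4 [Go, §4]. Their Euler characteristics and signatures agree. So

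$$4|m|=|c_1^2(X_K\cup V)-c_1^2(X_T\cup V)|=|c_1^2(X)|,$$

where $X=X_K\cup_M-X_T$ carries the line bundle obtained by gluing the two determinant bundles.

The group H₂(X) has a basis Σ, Â, where Â is A₀ capped by the two cocores. Up to an overall sign,

$$\Sigma^2=0,\qquad\Sigma\cdot\hat A=1,\qquad\hat A^2=Q(A_0)=-n.$$

We have c₁(Σ) = 2−2g. The two cocores contribute to c₁(Â) equally and with opposite signs, so c₁(Â) = e. Thus

$$\pm c_1^2(X)=2e(2-2g)+n(2-2g)^2=-4(g-1)\big(e-(g-1)n\big).$$

By Proposition 4, e − (g−1)n > 0, and the lemma follows. ∎

Put

$$I=e-(2g-3)n.$$

By Proposition 4, I ≥ 1.

**Lemma 8.** *The integer I is even, and |δ−m+1| = I−1.*

*Proof.* Let K₀ = T(2,2g₀+1) with g₀ large. Put G = g+g₀ and M′ = S³₀(K#K₀). We compute $HF^+(M',\mathfrak s_{G-2})$ in two ways.

*From the knot complex.* The top two generators of the complex of K₀ have Maslov gradings 0 and −1, and the first is a cycle. By the Künneth formula, the complex for $R_{G-2}(K\#K_0)$ contains the complex for $R_{g-2}(K)$ as a subcomplex. The quotient has one generator, of degree m−3.

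By Proposition 1 and (1), there are two possibilities.

- The group has dimension two, with grading difference δ−m+1 modulo 2G−4.
- The group vanishes, and δ−m+1 = −1.

*From the monodromy.* We use the following result of Lee–Taubes [LT] and Kutluhan–Lee–Taubes [KLT]; compare [BHS, §3]. Let M′ be the mapping torus of a nondegenerate area-preserving map of a surface of genus G ≥ 3, with H₁(M′) = ℤ. Then $HF^+(M',\mathfrak s_{G-2})$ is the homology of a complex generated by the fixed points, namely periodic Floer homology in degree one. Up to an overall sign, the relative grading modulo 2G−4 is the index of Hutchings [Hu]:

$$e(A)+Q(A)+CZ(\alpha)-CZ(\beta),\qquad\partial A=\alpha-\beta.\tag{3}$$

Its parity records whether the Lefschetz signs of α and β differ.

The manifold M′ is the union of the exteriors of K and K₀, with meridians identified. On the fiber of K₀, use the periodic monodromy, which has no fixed point.

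On the fiber of K, use Cotton-Clay's area-preserving smoothing of the pseudo-Anosov map [CC, §§3–4]. The orbit c remains a single nondegenerate orbit with rotation number in (−1,0). So CZ(c) = −1.

Near the one-pronged boundary, the smoothed map is the time-one map of an autonomous Hamiltonian flow. It has a single fixed point there, a saddle. At the boundary it is a small rotation, in whichever direction we choose. We choose the direction of the boundary rotation for K₀, and join the two maps by a twist without fixed points. The orbit β of the saddle is a meridian of K, with CZ(β) = 0 in the framing induced by the surgery framing of μ.

After a small perturbation to make all iterates nondegenerate, the complex has exactly two generators, c and β.

The chain A₁ = A₀ + nΣ has A₁·μ′ = 0. It can therefore be taken in the exterior of K, with boundary c−β. It has

$$e(A_1)=e-(2g-2)n,\qquad Q(A_1)=n.$$

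So (3) equals I−1. The two fixed points have opposite Lefschetz signs, so I is even. Again there are two possibilities.

- The group has dimension two, with grading difference I−1 modulo 2G−4.
- The group vanishes, and I−1 ≡ ±1 modulo 2G−4.

In either case δ−m+1 ≡ ±(I−1) modulo 2G−4. Neither integer depends on G, so taking G large proves the lemma. ∎

Lemma 8 gives |m| ≤ δ+I. By Lemma 7 and Proposition 1,

$$(g-2)\big(e-(g-2)n\big)=|m|-I\le\delta\le g-2.$$

Since g ≥ 3, e ≥ 1 and n ≤ 0, this forces e = 1 and n = 0. Then I = 1, although I is even. This contradiction proves the Theorem for g ≥ 3.

## 7. Proof of the Theorem for g = 2

Let E be the exterior of the link T ∪ μ ⊂ S³. Write H₁(E) multiplicatively, with generators X, the meridian of T, and Y, the meridian of μ. The longitude of T represents Y. The meridian of K represents $XY^n$.

### The Alexander polynomial of E

The manifold E fibers, with X of degree one and Y of degree zero. The fiber has Euler characteristic −4. So its twisted homology over ℚ(Y) is four-dimensional and concentrated in degree one. Normalize the Alexander polynomial as

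$$\Delta(X,Y)=\det(1-Xh_*),$$

where $h_*$ is the monodromy action on this homology.

By the Lefschetz formula, the term of Δ linear in X is the sum of the homology classes of the period-one orbits, weighted by their indices. Use the flow Φ, blown up along c and μ. Its only period-one orbits lie on the torus around μ. They represent $XY^n$ and have total index −1. So the linear term is $-XY^n$.

This normalization of Δ is the torsion of the Euler structure given by the flow; see [BH, §4.3], applied to the double of E. Duality for torsion [Tu] then gives

$$\Delta(X,Y)=X^4Y^d\,\Delta(X^{-1},Y^{-1}).$$

Here $X^4Y^d$ is Poincaré dual to minus the Euler class of the fiber tangent bundle, relative to the normal field of ∂E.

Evaluate this class on A₀ ∩ E. We have A₀·X = 0 and A₀·Y = −1. Along μ, the normal field gives the Seifert framing rather than the framing n, so the relative Euler number is e+n. Thus d = e+n, and

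$$\Delta=1-XY^n+X^2P(Y)-X^3Y^{d-n}+X^4Y^d$$

for some Laurent polynomial P.

Symmetrize Δ by dividing by $X^2Y^{d/2}$. Let $(H_{ij})$ be the Hessian of the result at (1,1), in the variables log X and log Y. The term containing P does not contribute to H₁₁ or H₁₂, and we find

$$H_{11}=6,\qquad H_{12}=d+2n=e+3n.\tag{4}$$

### Two surgery descriptions of one manifold

Fill E along the slope +1 of T and along the meridian of K. The resulting manifold has two descriptions.

- It is (n−1)-surgery on μ in the homology sphere S³₁(T). There XY = 1, so μ has Alexander polynomial $\Delta(Y^{-1},Y)$.
- It is (n−1)-surgery on c in the sphere S³ containing K. There $XY^n=1$, so c has Alexander polynomial $\Delta(Y^{-n},Y)$.

In the second description, the meridian of c is $Y^{-1}$, and the filling curve represents $XY=(Y^{-1})^{n-1}$. This gives the stated coefficient. Both Alexander polynomials follow from the Torres formula, since the linking numbers are one.

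For a knot J in a homology sphere Z and an integer p ≠ 0, the Casson–Walker invariant satisfies [BL]

$$\lambda(Z_p(J))=\lambda(Z)+\lambda(S^3_p(\text{unknot}))+\frac{\Delta_J''(1)}{2p}.$$

We have λ(S³₁(T)) = 3, and n−1 ≠ 0 by Proposition 4. Comparing the two descriptions gives

$$3+\frac{H_{11}-2H_{12}+H_{22}}{2(n-1)}=\frac{n^2H_{11}-2nH_{12}+H_{22}}{2(n-1)}.$$

Since H₁₁ = 6, this simplifies to H₁₂ = 3n. By (4), e = 0, contradicting Proposition 4. This completes the proof of the Theorem. ∎
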